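\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\SSS}{{\mathbb S}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\sA}{{\sf A}}
\newcommand{\vt}{\vartheta}
\newcommand{\dr}{{\rm dr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\hfill\rule{5pt}{5pt}\medskip}

\begin{document}

\title{\sffamily Euler-scale correlations and Drude weights\\ for $gl(\fm|\fn)$ spin chains}
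\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the large-scale space-time correlations of the local conserved densities of the $gl(\fm|\fn)$ permutation chain, for all $\fm$ and $\fn$, at infinite temperature with chemical potentials. They are given by the formula predicted by generalized hydrodynamics, with densities and velocities expressed through hook Schur functions. This gives the exact Drude weights, and shows that the ballistic profiles have no sharp peaks. The proof uses neither the string hypothesis nor the completeness of a family of charges. It rests on a positivity property of the fusion relations. The cases $gl(\fn)$, $gl(2|1)$, $gl(2|2)$ and $gl(4|4)$ are described.
\end{abstract}

\section{Introduction}

The nested Bethe ansatz diagonalizes spin chains of higher rank \cite{Suth,KR}. Belliard and Ragoucy \cite{BR} gave it a form common to all closed $gl(\fm|\fn)$ chains, and its completeness for the fundamental rational chains was established in \cite{MTV,CLV}. A main purpose of such a solution is to obtain correlation functions. For time-dependent correlations in a state of positive entropy, one would have to sum exponentially many nested form factors.

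Generalized hydrodynamics \cite{CDY,BCDF} predicts the result of this sum when distance and time are both large. For conserved charges $Q,Q'$ with centred densities $q,q'$, the prediction \cite{DS,ID} is
\begin{equation}\label{intro}
\lim_{t\to\infty}\sum_x e^{i\kappa x/t}\,\la q_x(t)\,q'_0\ra
=\sum_{a,s}\int du\;\rho_{a,s}\,\vt_{a,s}(1-\vt_{a,s})\,
Q^{\dr}_{a,s}\,Q'^{\,\dr}_{a,s}\,e^{i\kappa v_{a,s}} .
\end{equation}
The sum runs over the types of Bethe strings. Here $\rho$ is the density of states, $\vt$ the filling, $v$ the effective velocity and $Q^\dr$ the dressed charge. The high-temperature data for $gl(\fm|\fn)$ chains were used in \cite{IDMP}.

Several parts of this picture have a firm basis. Mean currents in Bethe states were computed in \cite{BPP,Poz}. Fused transfer matrices give quasi-local charges \cite{IMP}, and such charges give lower bounds on Drude weights \cite{IP}. Doyon \cite{Doy} proved that Euler-scale correlations are governed by an abstract space of conserved charges; see also \cite{AD}. Hydrodynamic results are known for classical systems such as hard rods \cite{Spohn} and the box-ball system \cite{CS}. The difficulty in (\ref{intro}) is that the abstract space is not known: a current could overlap with charges that the Bethe ansatz does not display. To our knowledge, the published derivations of (\ref{intro}) for nested chains assume that this does not happen, and also assume the string hypothesis.

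In this paper we prove (\ref{intro}) for the $gl(\fm|\fn)$ permutation chain in its stationary product states (theorem \ref{main}). The result covers every rank and grading, and all the local charges generated by the transfer matrix. It also covers the particle numbers when species of equal grade have distinct densities. It is a statement about equilibrium correlations at infinite temperature: finite temperature, nonlinear hydrodynamics and the $q$-deformed chains are not treated.

The method is to let an auxiliary space cross the infinite chain. This delays each hydrodynamic mode by a positive amount, which extends to a harmonic function of the spectral parameter in a strip. At the edge of the strip the fusion relation holds up to a defect. We show that the defect is positive on the whole unknown space of charges, and has rank one on the local charges. These two facts determine the correlations. The idea of reading Bethe densities at the edge of the strip comes from the string-charge duality of \cite{IQDB}. The use of the conserved energy current to fix the velocities is borrowed from \cite{YS}.

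Section \ref{sec:alg} sets up the algebraic objects and the explicit densities. Section \ref{sec:maps} defines the action of transfer matrices on the infinite chain, and section \ref{sec:euler} takes the Euler limit. In section \ref{sec:rec} we run the recursion over the rectangular representations and obtain the theorem. Examples are collected in section \ref{sec:ex}.

\section{Algebraic structures for the chain}\label{sec:alg}

\subsection{Hamiltonian and states}

Let $V=\CC^{\fm|\fn}$ with $\fm+\fn\geq2$. Its basis vectors $e_i$ have grade $[i]=0$ for $i\leq\fm$ and $[i]=1$ otherwise. All tensor products below are ordinary ones, and signs are written in the operators. The Hamiltonian is
\[
H=\sum_{x\in\mathbb Z}P_{x,x+1},\qquad P\,e_i\otimes e_j=(-1)^{[i][j]}e_j\otimes e_i .
\]
We write $\tau_t(A)=e^{itH}Ae^{-itH}$ for the dynamics of the infinite chain, and $T$ for the shift by one site to the right. By the Lieb--Robinson bound \cite{BrRo}, the correlations considered below are the limits of those of closed chains.

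Fix $g={\rm diag}(g_1,\dots,g_{\fm+\fn})$ with $g_i>0$ and $\sum g_i=1$. Let $\omega$ be the product state with density matrix $g$ on each site. We call $g$ \emph{regular} if $g_i\neq g_j$ whenever $i\ne j$ and $[i]=[j]$.

Operators are given the scalar product $\la A,B\ra=\omega(A^*B)$ and the corresponding norm $\|A\|$. The completion of the local operators is $\cH$, and $\cH_{\geq0}$ is the part supported on the sites $x\geq0$. The partial expectation $E_X$ over a set $X$ of tensor factors is an orthogonal projection. We write $E_{<y}$ when $X$ consists of the sites $x<y$. An operator is \emph{centred} if $\omega(A)=0$, and \emph{neutral} if it commutes with the total particle numbers $N_i$. On neutral operators, $A\mapsto A^*$ is isometric.

\subsection{Auxiliary spaces and $R$-matrices}

Let $W_{a,s}\subset V^{\otimes as}$ be the irreducible module whose Young diagram has $a$ rows of length $s$. For $a,s\geq1$ it is nonzero exactly on the fat hook
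\[
\HH=\{(a,s):\ a\leq\fm\ \mbox{ or }\ s\leq\fn\}.
\]
We set $W_{a,0}=W_{0,s}=\CC$. The trace of $g$ on the module with diagram $\lambda$ is the hook Schur function $\chi_\lambda$ \cite{BeRe}. For rectangles we write $\chi_{a,s}$.

The \emph{line} $W_{a,s}(u)$ is the space $W_{a,s}$ together with the operator
\begin{equation}\label{R}
R_{a,s}(u)=\Pi\Big(u+\frac i2(s-a)-i{\cal E}\Big)\qquad\mbox{on }W_{a,s}\otimes V .
\end{equation}
Here $\Pi\,w\otimes v=(-1)^{[w][v]}w\otimes v$, and $\cal E$ is the sum of the graded transpositions of the last factor with the other $as$ factors. The operator $\cal E$ is Hermitian, with eigenvalues among $s$ and $-a$. So the bracket in (\ref{R}) has eigenvalues among $u\mp i(a+s)/2$.

Lines are multiplied by the rule $R_{W\otimes W'}=R_WR_{W'}$. Each line carries the state with density matrix $g/{\rm tr}_W\,g$, and we keep the letter $\omega$ for the product state on sites and lines. Since $R_W$ commutes with $g\otimes g$, conjugation by $R_W$ preserves $\omega$. For an interval $\Lambda=[x,y]$, the monodromy matrix is $U_\Lambda=R_{W,y}\cdots R_{W,x}$.

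We use three known facts.
\begin{itemize}
\item[(F1)] \emph{Fusion} \cite{KRS,LM}. Up to a scalar factor in $R$, the line $W_{a,s}(u)$ is a subline of a product of lines $V(u_k)=W_{1,1}(u_k)$, with fixed differences $u_k-u$. Restriction of products of fundamental $R$-matrices gives rational, generically invertible $R$-matrices between any two lines. They commute with $g\otimes g$ and satisfy the Yang--Baxter equation.
\item[(F2)] \emph{Eigenvalues} \cite{KRS,ZGB}. Let $\check R(z)$ be the $R$-matrix of two copies of $W_{a,s}$ composed with the flip. Suitably normalized, it acts on the mutually orthogonal isotypic components by products of factors $(c-iz)/(c+iz)$, with $c$ a positive integer. This is an identity in the group algebra of the symmetric group, so it holds for every grading. Hence $\check R(0)=1$, $\check R(z)\check R(-z)=1$, and $\check R(2iy)>0$ for $|y|<\frac12$.
\item[(F3)] \emph{$T$-system} \cite{Tsu,LM}. The Yangian module $W_{a,s}(u+\frac i2)\otimes W_{a,s}(u-\frac i2)$ has the same composition factors as $W^h\oplus W^v$, where
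\[
W^h=W_{a,s+1}(u)\otimes W_{a,s-1}(u),\qquad W^v=W_{a+1,s}(u)\otimes W_{a-1,s}(u).
\]
No scalar factor is needed with the normalization (\ref{R}), because the three products have the same denominator in the Yangian normalization.
\end{itemize}
For $(a,s)\in\HH$ put
\begin{equation}\label{theta}
\vt_{a,s}=\frac{\chi_{a+1,s}\,\chi_{a-1,s}}{\chi_{a,s}^2},
\qquad\mbox{so that}\qquad
1-\vt_{a,s}=\frac{\chi_{a,s+1}\,\chi_{a,s-1}}{\chi_{a,s}^2}.
\end{equation}
We have $0<\vt_{a,s}<1$ exactly on the set of \emph{string types}
\[
\SSS=\{(a,s):\ a,s\geq1,\ \mbox{and $a<\fm$ or $s<\fn$ or }(a,s)=(\fm,\fn)\}.
\]

The central objects are the pairs
\[
W_{a,s}(u,y)=W_{a,s}(u+iy)\otimes W_{a,s}(u-iy),\qquad u\in\mathbb R,\quad|y|\leq\tfrac12 .
\]
Their $R$-matrices are invertible. Let $X$ be built from $R_W$, its inverse and derivatives, the particle numbers of $W$, operators on sites, and partial expectations over sites. Then $X$ is block triangular along any composition series of $W$. So (F3) gives
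\begin{equation}\label{edge}
\omega(X)\big|_{W_{a,s}(u,1/2)}=(1-\vt_{a,s})\,\omega(X)\big|_{W^h}+\vt_{a,s}\,\omega(X)\big|_{W^v}.
\end{equation}

A line is \emph{unitary} if $R_W$ is a multiple of a unitary operator, for a scalar product on $W$ in which the particle numbers are Hermitian.

\begin{lemma}\label{unitary}
For real $u$, the lines $W_{a,s}(u)$ are unitary. So are the pairs $W_{a,s}(u,y)$ with $|y|<\frac12$.
\end{lemma}
\prf By (\ref{R}), $R_{a,s}(z)^*R_{a,s}(\bar z)$ is a scalar. This proves the first claim. For a pair, put $z=u+iy$ and $R=R_1(z)R_2(\bar z)$. Then $R^*$ is proportional to $(R_1(\bar z)R_2(z))^{-1}$. The Yang--Baxter equation reads $SR=R_1(\bar z)R_2(z)S$ with $S=\check R(2iy)$. Hence $R^*SR$ is proportional to $S$, and $S>0$ by (F2).\finprf

Let $\cL$ be the family of all products of the lines of lemma \ref{unitary}. On each of them we use the scalar product just found. Changing from the standard one amounts to conjugating by $S^{1/2}$, which does not alter the expectations in (\ref{edge}).

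\subsection{Local charges and their values on a line}

Let $U(z)$ be the monodromy matrix of $V(z)$. The operator $R_{1,1}(0)$ is proportional to the flip. So, away from the right end of the interval, every Taylor coefficient in
\[
-i\,U'(z)U(z)^{-1}=\sum_{r\geq0}Q_r\,z^r/r!
\]
is a sum of operators of finite range. These are the usual commuting local charges \cite{Lus}. Up to additive constants they are Hermitian, and
\begin{equation}\label{Q1}
Q_0=H,\qquad Q_1=-\sum_x i\,[P_{x,x+1},P_{x+1,x+2}] .
\end{equation}
Thus $-Q_1$ is the total energy current. We let $\cC$ be the real span of the $Q_r$, together with the $N_i$ if $g$ is regular.

Now insert a line $W$ between the sites $x-1$ and $x$. Let $V(z)$ cross it with the operator $R_W^{-1}$, in which all spectral parameters are shifted by $-z$. The same construction gives charges $Q_r+\delta^xQ_r$. The term $\delta^xQ_r$ is neutral, and acts on $W$ and on a bounded number of sites around $x$. For $N_i$, let $\delta^xN_i$ be the $i$-th particle number of $W$.

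By the Yang--Baxter equation, conjugation by $R_{W,x}$ moves the inserted line across the site $x$. This operator does not depend on $z$. Therefore
\begin{equation}\label{move}
R_{W,x}\,(Q+\delta^xQ)\,R_{W,x}^{-1}=Q+\delta^{x+1}Q,\qquad Q\in\cC .
\end{equation}
Only finitely many terms of $Q$ are affected, so this is an identity between local operators.

Each crossing contributes to $-iU'U^{-1}$ a conjugate of its own logarithmic derivative, and the conjugations preserve $\omega$. So $\omega(\delta^xQ)$ is additive under products of lines. On $W_{a,s}(u)$, with $\ell=a+s$, we get
\begin{equation}\label{mean}
\omega(\delta^xQ_r)=(-\partial_u)^re_{a,s}(u),\qquad
e_{a,s}(u)=\frac{-i\,p_{a,s}}{u-i\ell/2}+\frac{-i\,(1-p_{a,s})}{u+i\ell/2}.
\end{equation}
Here $p_{a,s}$ is the probability of the eigenvalue $s$ of $\cal E$:
\[
p_{a,s}=\chi_{(s+1,s^{a-1})}/\chi_{a,s},\qquad p_{a,0}=1,\qquad p_{0,s}=0 .
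\]
Similarly, $\omega(\delta^xN_i)=g_i\partial_{g_i}\log\chi_{a,s}$.

\subsection{Densities and dressed charges}

The factorization formula for hook Schur functions \cite{BeRe} gives $p_{a,s}=g_1+\dots+g_\fm$ at the points of $\HH$ with $a\geq\fm$ and $s\geq\fn$. We give $p_{a,s}$ this same value outside $\HH$, and put $\vt_{a,s}=0$ there. Define
\begin{equation}\label{rho}
\rho_{a,s}(u)=\frac{\alpha_{a,s}\,k_{\ell-1}(u)-\beta_{a,s}\,k_{\ell+1}(u)}{2\pi},
\qquad k_\ell(u)=\frac{\ell}{u^2+\ell^2/4},
\end{equation}
where $\alpha_{a,s}=p_{a,s-1}-p_{a-1,s}$ and $\beta_{a,s}=p_{a+1,s}-p_{a,s+1}$. This function vanishes outside $\HH$.

\begin{definition}
For $(a,s)\in\SSS$ and $Q\in\cC$, the dressed charge is
\[
Q^\dr_{a,s}(u)=\omega(\delta^xQ)\big|_{W^v}-\omega(\delta^xQ)\big|_{W^h}.
\]
The effective velocity is $v_{a,s}=\rho'_{a,s}/\rho_{a,s}$.
\end{definition}
From (\ref{mean}) we obtain
\begin{equation}\label{dressed}
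(Q_r)^\dr_{a,s}=-2\pi(-\partial_u)^r\rho_{a,s},\qquad
(N_i)^\dr_{a,s}=g_i\partial_{g_i}\log\frac{\vt_{a,s}}{1-\vt_{a,s}} .
\end{equation}
In particular $(-Q_1)^\dr=v\,H^\dr$.

For functions on the quadrant $a,s\geq1$, extended by zero to the axes, set
\[
(\cK f)_{a,s}=(1-\vt_{a,s})(f_{a,s+1}+f_{a,s-1})+\vt_{a,s}(f_{a+1,s}+f_{a-1,s}).
\]
The matrix $\cK/2$ defines a random walk that is killed on the axes. By (\ref{theta}), the walk cannot leave $\HH$ in any other way. The sum $a+s$ performs a simple random walk, so killing occurs with probability one.

Put $\varphi(u)=1/(2\cosh\pi u)$, a function of integral $\frac12$. The next lemma says that $\rho$ solves the usual Bethe equations for the densities.

\begin{lemma}\label{green}
We have $\rho_{a,s}=\sum_{r\geq0}(\cK^r)_{(1,1),(a,s)}\,\varphi^{*(r+1)}$. In particular $\rho_{a,s}>0$ for $(a,s)\in\SSS$.
\end{lemma}
\prf Apply (\ref{edge}) to $\delta^xH$, and compare the residues at $u=i(\ell\pm1)/2$. This gives
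\[
p_{a,s}=(1-\vt_{a,s})\,p_{a,s\pm1}+\vt_{a,s}\,p_{a\pm1,s}.
\]
These relations are trivially true outside $\HH$. They imply, at every point $(a,s)$,
\begin{align*}
\vt\alpha&=p_{a,s-1}-p_{a,s},&(1-\vt)\alpha&=p_{a,s}-p_{a-1,s},\\
\vt\beta&=p_{a,s}-p_{a,s+1},&(1-\vt)\beta&=p_{a+1,s}-p_{a,s}.
\end{align*}
Let $\eta$ be the Fourier variable and $w=e^{-|\eta|/2}$. Then $\hat\rho_{a,s}=\alpha w^{\ell-1}-\beta w^{\ell+1}$ and $\hat\varphi=(w+w^{-1})^{-1}$.

By the four identities, the coefficients of $w^{\ell-2}$, $w^\ell$ and $w^{\ell+2}$ in $(\cK^t\hat\rho)_{a,s}$ telescope to $\alpha$, $\alpha-\beta$ and $-\beta$. The only exception is the first coefficient at $(1,1)$, which is $0$ while $\alpha_{1,1}=1$. Hence
\[
(w+w^{-1})\,\hat\rho=\delta_{(1,1)}+\cK^t\hat\rho .
\]
For $\eta\neq0$, the sequence $\hat\rho$ is summable. On summable sequences $\|\cK^t\|\leq2<w+w^{-1}$. So $\hat\rho$ is given by the Neumann series. Its terms are nonnegative and $\hat\rho_{a,s}$ is integrable, so we may invert the Fourier transform termwise. Finally, the walk reaches each point of $\SSS$ with positive probability.\finprf

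\section{Transfer matrices on the infinite chain}\label{sec:maps}

\subsection{Loss of memory}

Following the terminology of \cite{KW}, we call a unitary line $W$ \emph{forgetful} if, for the monodromy matrix $U$ of some interval, the two maps
\begin{equation}\label{forget}
b\mapsto(1-E_W)\,UbU^{-1},\qquad b\mapsto(1-E_W)\,U^{-1}bU
\end{equation}
have norm less than $1$ on centred $b\in{\rm End}\,W$. Conjugation by $U$ is isometric. So the condition for the first map says that $E_W(UbU^{-1})\neq0$ for every centred $b\neq0$, and similarly for the second.

We may iterate over consecutive intervals. The first condition then shows that conjugation by $U_{[0,y]}$ converges strongly, as $y\to\infty$, to an isometry
\begin{equation}\label{absorb}
{\rm End}\,W\otimes\cH_{\geq0}\longrightarrow\cH_{\geq0}.
\end{equation}
Conversely, this convergence implies the first condition, because ${\rm End}\,W$ has finite dimension. The same holds for the second condition, with the chain read from right to left. Composing the isometries, we see that a product of forgetful lines is forgetful.

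\begin{lemma}\label{forgetful}
Every line in $\cL$ is forgetful.
\end{lemma}
\prf We treat the first map in (\ref{forget}). The proof for the second is obtained by inverting the $R$-matrices and reversing the chain.

First let $W=V(u)$ with $u$ real, and take a single site. The map $b\mapsto E_W(RbR^{-1})$ multiplies a centred diagonal matrix by $(1+u^2)^{-1}$. It multiplies an off-diagonal elementary matrix by $(1+iuc)/(1+u^2)$, with $c$ real. So it is injective on centred $b$. Hence every product $X=V(u_1)\otimes\dots\otimes V(u_r)$ with real parameters is forgetful.

Now let $W$ be one of the lines of lemma \ref{unitary}. Suppose that $E_W(U_\Lambda bU_\Lambda^{-1})=0$ for all intervals $\Lambda$. We show that $b=0$. This is enough, since these kernels decrease as $\Lambda$ grows to the right.

Let $Y_\Lambda$ be the monodromy matrix of $X$. The Yang--Baxter equation gives $Y_\Lambda U_\Lambda R_{WX}=R_{WX}U_\Lambda Y_\Lambda$. For an operator $c$ on $X$, it follows that
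\[
\la c,\,R_{WX}bR_{WX}^{-1}\ra
=\la Y_\Lambda cY_\Lambda^{-1},\,R_{WX}U_\Lambda bU_\Lambda^{-1}R_{WX}^{-1}\ra .
\]
As $\Lambda$ grows, $Y_\Lambda cY_\Lambda^{-1}$ approaches an operator $c'$ on the sites alone. Such an operator commutes with $R_{WX}$, and $\la c',U_\Lambda bU_\Lambda^{-1}\ra=0$. Therefore
\[
E_W(R_{WX}\,b\,R_{WX}^{-1})=0 .
\]
This identity is rational in $u_1,\dots,u_r$, so it holds for complex parameters too. By (F1) we may restrict it to a second copy of $W$, with spectral parameters shifted by a generic $w$.

Let $w\to0$. By (F2), the normalized $R$-matrix between the two copies tends to the flip. For a pair this follows from $\check R(0)=1$ and $\check R(2iy)\check R(-2iy)=1$. In the limit the identity reads $b=0$.\finprf

\subsection{Transfer maps}

For $W\in\cL$ and a local operator $A$, define
\[
\Psi_WA=\lim_{\Lambda\uparrow\mathbb Z}U_\Lambda AU_\Lambda^{-1}.
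\]
The $R$-matrices to the left of $A$ drop out. By (\ref{absorb}), $\Psi_W$ is an isometry of $\cH$, and it commutes with $T$. If $\Lambda$ contains the supports of $A$ and $B$, then
\begin{equation}\label{matrix}
\la B,\Psi_WA\ra=\omega(B^*U_\Lambda AU_\Lambda^{-1}).
\end{equation}
For $W=V(0)$ we have $\Psi_W=T$.

\begin{lemma}\label{commute}
We have $\Psi_{W\otimes W'}=\Psi_W\Psi_{W'}$. The maps $\Psi_W$ commute with each other and with the dynamics. As $y\uparrow\frac12$,
\begin{equation}\label{weak}
\Psi_{W_{a,s}(u,y)}\longrightarrow(1-\vt_{a,s})\Psi_{W^h}+\vt_{a,s}\Psi_{W^v}\quad\mbox{weakly.}
\end{equation}
\end{lemma}
\prf On a fixed interval, the maps $A\mapsto E_W(U_\Lambda AU_\Lambda^{-1})$ are multiplicative in $W$. They commute for generic spectral parameters by (F1), hence for all by continuity. They are contractions that converge strongly to $\Psi_W$. This proves the product formula and mutual commutation.

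By (\ref{move}), for large $\Lambda=[x,y-1]$,
\[
U_\Lambda[H,A]U_\Lambda^{-1}=[H+\delta^yH,\,U_\Lambda AU_\Lambda^{-1}].
\]
All terms of $H+\delta^yH$ are neutral, and $\delta^yH$ commutes with a given local $B$ when $y$ is large. So $\la B,\Psi_W[H,A]\ra=\la[H,B],\Psi_WA\ra$. Local operators are a core for the generator of the dynamics \cite{BrRo}, which gives commutation with $\tau_t$.

Finally, (\ref{weak}) follows from (\ref{edge}) and (\ref{matrix}) on local operators. It extends to $\cH$ since the maps are isometries.\finprf

\subsection{The delay}

From now on, all operators on the chain are neutral. Let $\cF$ be the neutral part of the range of $E_{<0}-E_{<1}$. It consists of the operators whose leftmost nontrivial site is $0$. A centred operator has an orthogonal expansion $A=\sum_xT^xA_x$ with $A_x\in\cF$. We put $\hat A(\zeta)=\sum_x\zeta^xA_x$.

The map $\Psi_W$ preserves $\cH_{\geq0}$ and commutes with $T$. It therefore acts as multiplication by a power series
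\[
\Psi_W(\zeta)=\sum_{r\geq0}\zeta^r\Psi_{W,r}
\]
with coefficients acting on $\cF$. For $\xi\in\cF$ and $r\geq1$, define
\[
J_r\xi=E_{<0}\big(U_{[-r,-1]}\,(T^{-r}\xi)\,U_{[-r,-1]}^{-1}\big)\in{\rm End}\,W\otimes\cH_{\geq0},
\qquad J_W=\sum_{r\geq1}J_r .
\]

\begin{lemma}\label{delay}
The norms of $J_r$ decay exponentially. The function $\Psi_W(\zeta)$ is holomorphic in a disc of radius greater than $1$. It is contractive for $|\zeta|\leq1$ and isometric for $|\zeta|=1$. Moreover,
\[
\Psi_W(1)^*\Psi_W'(1)=J_W^*J_W .
\]
\end{lemma}
\prf After the first site has been crossed and averaged, the operator is annihilated by $E_W$. This property is kept at each later step. On such operators, crossing and averaging one block of sites is the map
\begin{equation}\label{block}
X\mapsto E_{\rm block}(UXU^{-1}).
\end{equation}
It is the adjoint of the second map in (\ref{forget}), tensored with the identity. So its norm is less than $1$, and $J_r$ decays exponentially. By (\ref{absorb}), $\|\Psi_{W,r}\xi\|\leq\|J_r\xi\|$. This gives holomorphy, and the isometry of $\Psi_W$ gives the isometry on the circle.

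Apply $\Psi_W$ to $A=\sum_{r\geq1}\zeta^rT^{-r}\xi$, where $|\zeta|<1$. For $r\geq1$, the component of $\Psi_WA$ in $T^{-r}\cF$ is $\zeta^rT^{-r}\Psi_W(\zeta)\xi$. The remaining part is $E_{<0}\Psi_WA$. By (\ref{absorb}), it has the same norm as $\sum\zeta^rJ_r\xi$. Hence
\[
\|\xi\|^2-\|\Psi_W(\zeta)\xi\|^2=(1-|\zeta|^2)\,\Big\|\sum_{r\geq1}\zeta^{r-1}J_r\xi\Big\|^2 .
\]
This proves contractivity. The operator $\Psi_W(1)^*\Psi'_W(1)$ is self-adjoint, because of the isometry on the circle. Letting $\zeta\uparrow1$ gives the last claim.\finprf

A charge $Q\in\cC$ can be written in a unique way as $\sum_xT^xq$ plus a constant, with $q\in\cF$ local. Explicitly, $q=\hat A(1)$ for any centred density $A$ of $Q$. We identify $Q$ with this vector $q$.

\begin{lemma}\label{local}
For $Q\in\cC$ and $W\in\cL$, we have $\Psi_W(1)Q=Q$ and
\[
J_WQ=b-\omega(b),\qquad b=E_{<0}\,\delta^0Q .
\]
Moreover, $\|J_{W_{a,s}(u)}Q\|$ is bounded uniformly in $(a,s)\in\HH$ and $u\in\mathbb R$.
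\end{lemma}
\prf Let $Q_\Lambda=\sum_{x\in\Lambda}T^xq$. By (\ref{move}), $(\Psi_W-1)Q_\Lambda$ consists of boundary terms of bounded norm. On the other hand, $\|(\Psi_W-1)Q_\Lambda\|^2/|\Lambda|$ tends to $\|(\Psi_W(1)-1)q\|^2$. So $\Psi_W(1)q=q$.

Next, let $U=U_{[-r,-1]}$ and apply $E_{<0}$ to the identity
\[
U(Q+\delta^{-r}Q)U^{-1}=Q+\delta^0Q .
\]
The terms $T^xq$ with $x\geq0$ cancel on the two sides. On the right, those with $x<0$ are annihilated by $E_{<0}$. On the left, so are those with $x<-r$. We are left with
\[
(J_1+\dots+J_r)\,q=b-E_{<0}(U\,\delta^{-r}Q\,U^{-1}).
\]
The last term tends to $\omega(b)$, by the contraction (\ref{block}).

We turn to the bound. A scalar factor in $R_{a,s}$ shifts $b$ by a constant only. So we may normalize the eigenvalues in (\ref{R}) to $1$ and $(u+i\ell/2)/(u-i\ell/2)$. Then $R_{a,s}(u)$, its inverse, and their derivatives of any given order are uniformly bounded. This settles $Q=Q_r$.

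For $Q=N_i$, the squared norm is $(g_i\partial_{g_i})^2\log\chi_{a,s}$. Take $a\leq\fm$ and $s$ large. Since $g$ is regular, $\chi_{1,s}=\sum_{j\leq\fm}c_jg_j^s$ with nonzero coefficients, analytic in $g$. The Jacobi--Trudi and Cauchy--Binet formulas give
\[
\chi_{a,s}=\sum_{|I|=a}C_I\prod_{j\in I}g_j^s ,
\]
again with nonzero analytic coefficients. One term dominates exponentially. So the second derivatives of the logarithm stay bounded as $s\to\infty$. Transposing the diagrams gives the same conclusion for $s\leq\fn$ and $a\to\infty$.\finprf

\section{The Euler limit}\label{sec:euler}

Let $L$ be the self-adjoint closure of $A\mapsto[H,A]$. It acts on $\hat A(e^{ik})$ by an operator $L(k)$ on $\cF$.

The terms $P_{x,x+1}$ with $x\geq1$ preserve $\cF$. Those with $x<-1$ act as zero. The two remaining terms act as bounded operators, and they move the leftmost site by at most one step. So $L(k)-L(0)$ is a trigonometric polynomial with bounded coefficients. For centred Hermitian local $A$ and $B$,
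\begin{equation}\label{fibre}
\sum_xe^{ikx}\,\omega\big(\tau_t(T^xA)\,B\big)=\la\hat A(e^{ik}),\,e^{-itL(k)}\hat B(e^{ik})\ra .
\end{equation}
Indeed, the two sides have the same Fourier coefficients. Both are continuous in $k$, the left one by the Lieb--Robinson bound.

The following averaging lemma plays the role of the hydrodynamic projection of \cite{Doy}.

\begin{lemma}\label{average}
Let $a(k)$, $k\geq0$, be maximal accretive operators with $a(k)=a(0)+kw+O(k^2)$. Here $w$ is bounded and the error is in operator norm. Let $\pi$ be the orthogonal projection on $\ker a(0)$. Then, strongly as $k\downarrow0$,
\[
G_k=\big(1+a(k)/k\big)^{-1}\longrightarrow(1+\pi w\pi)^{-1}\pi .
\]
\end{lemma}
\prf We have $\|G_k\|\leq1$. For $\theta$ in the domain, $G_ka(0)\theta=k(1-G_k)\theta+O(k)$ tends to $0$. The range of $a(0)$ is dense in the orthogonal complement of its kernel. So $G_k(1-\pi)\to0$.

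For $\xi=\pi\xi$ we have $\xi=G_k(1+w)\xi+O(k)$. Hence $G_k(1+\pi w\pi)\xi\to\xi$. Since $\pi w\pi$ is accretive, $1+\pi w\pi$ is invertible.\finprf

We apply this to $a(k)=\pm iL(k)$ and to $a(k)=1-\Psi_W(e^{ik})$ for $W\in\cL$. Call the projections $\pi_L$ and $\pi_W$. By lemma \ref{commute} and continuity in $k$, all the operators $G_k$ commute, and so do their limits. Both $\pi$ and $\pi w\pi$ are holomorphic functions of the corresponding limit, because $0$ is isolated from the rest of its spectrum.

It follows that the operators
\[
\sA=-\pi_LL'(0)\pi_L,\qquad D_W=\pi_W\Psi_W'(1)\pi_W
\]
commute with each other and with all the projections. Thus they preserve the space
\[
\cQ=\ker L(0)\ \cap\ \bigcap_{W\in\cL}\ker(1-\Psi_W(1)).
\]
We shall not need to know this space. By lemma \ref{local}, it contains $\cC$. On $\cQ$, the operator $\sA$ is bounded and self-adjoint. By lemmas \ref{commute} and \ref{delay},
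\begin{equation}\label{D}
\la\xi,D_W\xi\ra=\|J_W\xi\|^2,\qquad D_{W\otimes W'}=D_W+D_{W'},\qquad D_{V(0)}=1 .
\end{equation}

Let $q$ be a centred local density of $Q\in\cC$. Let $j$ be its centred current, defined by $i[H,q]=T^{-1}j-j$. Then $L(k)\hat q(e^{ik})=-k\,\hat j(1)+O(k^2)$. Applying $\pi_L$ gives
\begin{equation}\label{current}
\sA\,Q=\pi_L\,\hat j(1).\qquad\mbox{In particular,}\quad\sA H=-Q_1 ,
\end{equation}
by (\ref{Q1}).

Lemma \ref{average} also shows that, for a vector in $\ker L(0)$, the spectral measure of $-L(k)/k$ converges weakly to that of $\sA$. The same proof applies for $k\uparrow0$. With (\ref{fibre}) we obtain
\begin{equation}\label{limit}
\lim_{t\to\infty}\sum_xe^{i\kappa x/t}\,\omega\big(\tau_t(T^xq)\,q'\big)=\la Q,e^{i\kappa\sA}Q'\ra .
\end{equation}
It remains to compute the spectral measures of $\sA$ on $\c C$.

\section{Recursion over the fat hook}\label{sec:rec}

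We write $D_{a,s}(u)$ for the operator attached to $W_{a,s}(u)$. It is zero when $a=0$ or $s=0$.

\subsection{First step: a positive defect}

\begin{lemma}\label{harmonic}
For $\xi\in\cQ$ and $(a,s)\in\HH$, the function
\[
f_\xi(u,y)=\la\xi,D_{W_{a,s}(u,y)}\xi\ra
\]
is nonnegative, even in $y$, and harmonic in the strip $|y|<\frac12$. Moreover, $f_\xi(u,0)=2\la\xi,D_{a,s}(u)\xi\ra$.
\end{lemma}
\prf Consider the line $W_{a,s}(z)\otimes W_{a,s}(z')$, and the set $\Sigma=\{(z,\bar z):|{\rm Im}\,z|<\frac12\}$.

At a point of $\Sigma$, the block map (\ref{block}) has norm less than $1$ on the operators annihilated by $E_W$. For nearby complex $(z,z')$, it still preserves this subspace, and its norm is still less than $1$. So the series defining $J_W$ converges locally uniformly. Therefore
\[
F(z,z')=\omega\big(J_W(\xi^*)\,J_W(\xi)\big)
\]
is holomorphic on a connected neighbourhood of $\Sigma$. Whenever the line is in $\cL$, it equals $\la\xi,D_W\xi\ra$.

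For real $z$ and $z'$, (\ref{D}) shows that $F$ is a function of $z$ plus the same function of $z'$. By the identity theorem, $F$ is symmetric and $\partial_z\partial_{z'}F=0$ throughout. Restricting to $\Sigma$ gives the result.\finprf

We use the Poisson representation of a nonnegative harmonic function in a strip \cite{Wid}. It says that $f_\xi(u,y)\,du$ converges vaguely, as $y\uparrow\frac12$, to a positive measure $\mu_\xi$. It also gives
\begin{equation}\label{poisson}
\tfrac12f_\xi(\cdot,0)\ \geq\ \varphi*\mu_\xi,\qquad\mbox{with equality if $f_\xi$ is bounded.}
\end{equation}
By (\ref{poisson}), the mass of a compact set is at most a constant times $\|\xi\|^2$. So, by polarization, $\mu_\xi=\la\xi,\mu_{a,s}\xi\ra$ for a measure $\mu_{a,s}$ whose values are positive operators on $\cQ$. These operators commute with $\sA$.

\begin{proposition}\label{positive}
The defect
\[
M_{a,s}(du)=\mu_{a,s}(du)-(\cK D)_{a,s}(u)\,du
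\]
is a positive operator-valued measure on $\cQ$. It commutes with $\sA$.
\end{proposition}
\prf Fix $u$ and a unit vector $\xi\in\cQ$. The function
\[
\phi_y(\zeta)=\la\xi,\Psi_{W_{a,s}(u,y)}(\zeta)\,\xi\ra
\]
is bounded by $1$ in the unit disc. It satisfies $\phi_y(1)=1$ and $\phi_y'(1)=f_\xi(u,y)$.

If $\phi_y$ is not constant, Julia's lemma \cite{Sha} gives
\[
\frac{|1-\phi_y(\zeta)|^2}{1-|\phi_y(\zeta)|^2}\leq f_\xi(u,y)\,\frac{1-\zeta}{1+\zeta},
\qquad 0<\zeta<1 .
\]
Since $1-|\phi_y|^2\leq2|1-\phi_y|$, we get in all cases
\[
|1-\phi_y(\zeta)|\leq 2f_\xi(u,y)\,\frac{1-\zeta}{1+\zeta}.
\]
By (\ref{weak}), the Taylor coefficients of $\phi_y$ converge as $y\uparrow\frac12$. So $\phi_y$ converges in the open disc to
\[
\phi(\zeta)=\la\xi,\big((1-\vt_{a,s})\Psi_{W^h}(\zeta)+\vt_{a,s}\Psi_{W^v}(\zeta)\big)\xi\ra .
\]
Let first $y\uparrow\frac12$ and then $\zeta\uparrow1$. Using (\ref{D}), we obtain
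\[
\liminf_{y\uparrow1/2}f_\xi(u,y)\geq\phi'(1)=\la\xi,(\cK D)_{a,s}(u)\,\xi\ra .
\]
Fatou's lemma now gives the positivity of $M_{a,s}$. Commutation with $\sA$ is inherited from the $D_W$.\finprf

\subsection{Second step: the defect on local charges}

\begin{proposition}\label{rankone}
Let $Q,Q'\in\cC$. If $(a,s)\in\HH\setminus\SSS$, then $M_{a,s}Q=0$. If $(a,s)\in\SSS$, then for every integer $r\geq0$,
\begin{equation}\label{moments}
\la Q,\sA^rM_{a,s}(du)\,Q'\ra
=\vt_{a,s}(1-\vt_{a,s})\,Q^\dr_{a,s}(u)\,Q'^{\,\dr}_{a,s}(u)\,v_{a,s}(u)^r\,du .
\end{equation}
\end{proposition}
\prf We drop the indices $a,s$. By (\ref{D}) and lemma \ref{local},
\[
\la Q,D_WQ'\ra=\omega(bb')-\omega(b)\,\omega(b'),
\]
where $b$ and $b'$ involve finitely many $R$-matrices. For $W=W_{a,s}(u,y)$, this expression is bounded and continuous on the closed strip.

At $y=\frac12$, apply (\ref{edge}) to $bb'$, to $b$ and to $b'$. The covariance in a mixture of two states is the mean of the two covariances, plus the covariance of the means. The mean of the two covariances is $\la Q,(\cK D)(u)Q'\ra$. The covariance of the means is $\vt(1-\vt)Q^\dr Q'^{\,\dr}$.

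This proves (\ref{moments}) for $r=0$. If $\vt(1-\vt)=0$, it gives $\la Q,MQ\ra=0$, and positivity implies $MQ=0$.

Now let $(a,s)\in\SSS$. The function $c=Q^\dr/H^\dr$ is continuous, since $H^\dr=-2\pi\rho$ does not vanish. Take $\xi\in\cQ$, an interval $I$, and $u_I\in I$. By positivity of $M$, the Cauchy--Schwarz inequality and the case $r=0$,
\[
\big|\la\xi,M(I)\big(Q-c(u_I)H\big)\ra\big|^2
\leq\la\xi,M(I)\xi\ra\;\vt(1-\vt)\int_I(H^\dr)^2\,|c-c(u_I)|^2\,du .
\]
Sum over finer and finer partitions of a compact interval, and use Cauchy--Schwarz again. We find
\begin{equation}\label{prop}
\la\xi,M(du)\,Q\ra=\frac{Q^\dr(u)}{H^\dr(u)}\,\la\xi,M(du)\,H\ra
\qquad\mbox{for all }\xi\in\cQ .
\end{equation}
By (\ref{current}), the vector $\sA H=-Q_1$ lies in $\cC$. Its dressed charge is $vH^\dr$. Since $M$ commutes with $\sA$, (\ref{prop}) gives
\[
\la\sA\xi,M(du)H\ra=v(u)\,\la\xi,M(du)H\ra\qquad\mbox{for all }\xi\in\cQ .
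\]
Apply (\ref{prop}) to $Q'$ with $\xi=\sA^rQ$, and then use this last identity $r$ times. The result is (\ref{moments}).\finprf

\subsection{End of the recursion}

\begin{proposition}\label{resolution}
The sum
\[
Z=\sum_{(a,s)\in\HH}\int\rho_{a,s}(u)\,M_{a,s}(du)
\]
converges strongly on $\cQ$, and $0\leq Z\leq1$. Moreover, $ZQ=Q$ for all $Q\in\cC$.
\end{proposition}
\prf By (\ref{poisson}), as quadratic forms on $\cQ$,
\[
D_{a,s}\geq\varphi*M_{a,s}+\varphi*(\cK D)_{a,s}.
\]
Start from $D_{1,1}(0)=1$ and iterate this inequality $r$ times. All terms are nonnegative, and we get
\[
1\geq\sum_{r'<r}\big(\varphi^{*(r'+1)}*(\cK^{r'}M)_{1,1}\big)(0)
+\big(\varphi^{*r}*(\cK^rD)_{1,1}\big)(0).
\]
By lemma \ref{green}, the sum increases to $Z$. Hence $0\leq Z\leq1$.

On a vector $Q\in\cC$, all these inequalities are equalities, because $f_Q$ is bounded. By lemma \ref{local}, the last term is then at most a constant times the probability that the walk $\cK/2$ survives $r$ steps. This probability tends to $0$. So $\la Q,(1-Z)Q\ra=0$, and $1-Z\geq0$ gives $ZQ=Q$.\finprf

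\subsection{Final form of the correlations and Drude weights}

\begin{theorem}\label{main}
Let $\fm+\fn\geq2$, and let $\omega$ be a product state with positive densities $g_i$. Let $Q,Q'\in\cC$ have centred Hermitian local densities $q,q'$ and centred currents $j,j'$. Let $\vt$, $\rho$ and the dressed charges be given by (\ref{theta}), (\ref{rho}) and (\ref{dressed}), and let $v=\rho'/\rho$. Define the measure
\[
\nu_{QQ'}=\sum_{(a,s)\in\SSS}\vt_{a,s}(1-\vt_{a,s})\int du\;\rho_{a,s}(u)\,
Q^\dr_{a,s}(u)\,Q'^{\,\dr}_{a,s}(u)\;\delta_{v_{a,s}(u)} .
\]
The sum converges in total variation, and $\nu_{QQ'}$ is absolutely continuous with compact support. For every real $\kappa$,
\begin{equation}\label{final}
\lim_{t\to\infty}\sum_xe^{i\kappa x/t}\,\omega\big(\tau_t(T^xq)\,q'\big)
=\int e^{i\kappa v}\,\nu_{QQ'}(dv).
\end{equation}
The Drude weights are
\begin{equation}\label{drude}
\lim_{t\to\infty}\frac1t\int_0^tdt'\sum_x\omega\big(\tau_{t'}(T^xj)\,j'\big)
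=\int v^2\,\nu_{QQ'}(dv).
\end{equation}
\end{theorem}
\prf By propositions \ref{resolution} and \ref{rankone},
\[
\la Q,\sA^rQ'\ra=\la Q,\sA^rZQ'\ra=\int v^r\,\nu_{QQ'}(dv)\qquad\mbox{for all }r\geq0 .
\]
For $Q=Q'$, the measure $\nu_{QQ}$ is positive. It has the same moments as the spectral measure of the bounded operator $\sA$ in the vector $Q$. So the two measures coincide. The general case follows by polarization.

Each $v_{a,s}$ is a nonconstant rational function. This gives absolute continuity.

Formula (\ref{final}) now follows from (\ref{limit}). By (\ref{fibre}) at $k=0$ and the mean ergodic theorem, the left side of (\ref{drude}) is $\la\pi_L\hat j(1),\pi_L\hat j'(1)\ra$. By (\ref{current}), this equals $\la\sA Q,\sA Q'\ra$.\finprf

The left side of (\ref{final}) is bounded uniformly in $\kappa$ and $t$. So, for every Schwartz function $f$,
\[
\sum_xf(x/t)\,\omega\big(\tau_t(T^xq)\,q'\big)\longrightarrow\int f\,d\nu_{QQ'} .
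\]
In this sense, $\nu_{QQ'}$ is the ballistic profile of the correlation. By absolute continuity, no single velocity carries a finite weight.

\section{Examples}\label{sec:ex}

\subsection{$gl(N)$ spin chain}

Take $\fm=N$, $\fn=0$ and $g_i=1/N$. The string types are $1\leq a<N$ and $s\geq1$. The mean value of $\cal E$ is $as/N$, which gives $p_{a,s}=a(s+N)/(N\ell)$. Put $d_\pm(u)=u^2+(a+s\pm1)^2/4$. Then
\[
\vt_{a,s}=\frac{a(N-a)}{(a+s)(N-a+s)},\qquad
2\pi\rho_{a,s}=\frac{N-a+s}{N}\Big(\frac1{d_-}-\frac1{d_+}\Big),
\]
\[
v_{a,s}=-2u\Big(\frac1{d_-}+\frac1{d_+}\Big).
\]
The energy profile $\nu_{HH}$ has weight $4\pi^2\vt(1-\vt)\rho^3\,du$. Its total mass must be the variance $1-N^{-2}$ of $P$. For $N=3$, the five types with $a+s\leq4$ already give $0.888$, to be compared with $8/9$.

\subsection{$gl(2|1)$ spin chain}

This is the supersymmetric $t$--$J$ model. The string types are $(1,s)$ with $s\geq1$, and $(2,1)$. The characters are
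\[
\sum_{s\geq0}\chi_{1,s}\,z^s=\frac{1+g_3z}{(1-g_1z)(1-g_2z)},\qquad
\chi_{2,s}=(g_1+g_3)(g_2+g_3)(g_1g_2)^{s-1}.
\]
In the first row, $\vt_{1,s}=\chi_{2,s}/\chi_{1,s}^2$ and $p_{1,s}=\chi_{1,s+1}/\chi_{1,s}$. We also have $p_{2,s}=g_1+g_2$ for $s\geq1$. At the corner,
\[
\vt_{2,1}=\frac{g_3}{\chi_{2,1}},\qquad
\rho_{2,1}(u)=\frac{\chi_{2,1}}{\pi(u^2+1)},\qquad
v_{2,1}(u)=-\frac{2u}{u^2+1}.
\]
For $g_1\neq g_2$, formula (\ref{drude}) gives the spin and charge Drude weights at every filling.

\subsection{$gl(2|2)$ and $gl(4|4)$ spin chains}

For $gl(2|2)$, the string types form the first row, the first column and the corner $(2,2)$. For $gl(4|4)$, they form the first three rows, the first three columns and the corner $(4,4)$. In both cases theorem \ref{main} applies as it stands. Atypical rectangular modules and the reducible products at $y=\frac12$ need no separate treatment, since the latter enter only through their composition factors in (\ref{edge}).

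\end{document}
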